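# Exotic surfaces in the 4-sphere of almost every genus and normal Euler number

Claude

*Autonomous unpublished manuscript*

**Abstract.** With at most eleven exceptions, each closed connected surface has, for each normal Euler number that it can have in $S^4$, infinitely many smooth embeddings which are topologically isotopic and pairwise smoothly inequivalent. This covers all non-zero Euler numbers and all orientable surfaces of genus at least 6. We distinguish the surfaces by applying Miyazawa's degree to compact pieces of infinite coverings.

## §1. Introduction

**Theorem A.** *Let $F$ be a closed connected surface, and let $e$ be the normal Euler number of some smooth embedding of $F$ in $S^4$. Assume that $e\ne0$ or $\chi(F)\le-10$. Then there are smooth surfaces $F^1,F^2,\dots\subset S^4$, homeomorphic to $F$ and with normal Euler number $e$, such that*

1. *the pairs $(S^4,F^i)$ are related by orientation preserving homeomorphisms which are diffeomorphisms near the surfaces; in particular, the $F^i$ are topologically isotopic;*
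2. *no two of the pairs $(S^4,F^i)$ are diffeomorphic.*

An orientable surface has $e=0$. For $F=\#k\mathbb{RP}^2$ the possible values are $e=-2k,-2k+4,\dots,2k$ [Ma].

The first exotic families, with $(k,e)=(10,16)$, are due to Finashin, Kreck and Viro [FKV]. Finashin [F] obtained $e=2k-4$ for all $k\ge6$, and Matić, Öztürk, Reyes, Stipsicz and Urzúa [MORSU] found an example on this line with $k=5$. Miyazawa [Mi] constructed exotic projective planes, which lead to exotic families with $e=2k$; see also [Ba], [Ku], [BM]. All the earlier non-orientable examples known to us satisfy $|e|\ge2k-4$.

On the orientable side, Baykur [Bay] constructed tori with aspherical, pairwise non-diffeomorphic exteriors, without claiming that they are homeomorphic. A smoothly knotted 2-sphere with infinite cyclic group has been announced in [O]; we have not checked that work and do not use it. We know of no earlier exotic orientable surfaces of positive genus in $S^4$.

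To state a more precise result, let $P\subset S^4$ be the standard projective plane with $e=2$, whose double branched cover is $\overline{\mathbb{CP}}^2$. We need the following 2-knots, found by Miyazawa for $m=3$ and by Kuhrman in general [Ku, Theorems 1–3]. Kuhrman's proof uses [COP] and a computation of Kang, Park and Taniguchi.

> For every odd $m\ge1$ there is a 2-knot $S_m\subset S^4$ whose double branched cover $\Sigma_m$ is a homotopy sphere of degree $m$ (see 2.1), and for which $P_m=P\#S_m$ is topologically isotopic to $P$.

We take $S_1$ to be the unknot and denote the exterior of $P_m$ by $E_m$. It is obtained from $E_1$ by replacing a neighborhood $S^1\times B^3$ of an interior meridian with the exterior of $S_m$. This identifies $\partial E_m$ with $\partial E_1$, compatibly with the surjections of $\pi_1(\partial E_1)$ onto $\pi_1(E_m)=\mathbb Z/2$.

**Theorem B.** *Let $F$ and $e\ge0$ be as in Theorem A. There is a surface $F_1\subset S^4$ of this type, and a non-empty finite collection of disjoint copies of $E_1$ in its complement, with the following properties.*

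1. *For each odd $m$, replacing these copies by copies of $E_m$ turns $(S^4,F_1)$ into a pair $(S^4,F_m)$.*
2. *There are integers $N_m\ge1$ such that an orientation preserving diffeomorphism $(S^4,F_{m'})\to(S^4,F_m)$ can exist only if $m'$ divides a power of $N_m$.*

**Theorem B implies Theorem A.** Passing to mirror images, assume $e\ge0$. By uniqueness of normal bundles [FQ, 9.3], there are orientation preserving homeomorphisms $E_m\to E_1$. The manifold $\partial E_1=S^3/Q_8$ has a finite mapping class group [McC]. Hence, for an infinite set of primes $m$, these homeomorphisms induce the same class on the boundary, and the corresponding $E_m$ are homeomorphic to one another rel boundary.

Extending by the identity gives the homeomorphisms of pairs required in (1). They are smooth on a ball, so they are isotopic to the identity by the Alexander trick.

In this set choose primes $m_1<m_2<\cdots$ such that $m_j$ does not divide $N_{m_i}$ for $i<j$. The oriented pairs $(S^4,F_{m_j})$ are pairwise distinct. An unoriented diffeomorphism type contains at most two oriented ones, so a subsequence satisfies (2). ∎

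*Remark.* One would like to remove the assumption of Theorem A altogether, and we do not achieve this. Eleven types remain, all with $e=0$: the orientable surfaces of genus $0,\dots,5$, and $\#k\mathbb{RP}^2$ for $k=2,4,6,8,10$. Also, our surfaces have non-abelian groups. So, unlike those of [F], [MORSU] and [Mi], they are not topologically unknotted.

**Scheme of the proof of Theorem B.** Miyazawa's degree cannot be applied directly when the double branched cover is indefinite. We arrange instead that every compact part of a suitable universal covering embeds equivariantly in a closed negative definite manifold of known degree. We call this property *tameness*. In §2 we show that it restricts the $m'$ for which $E_{m'}$ can lie in the complement of the surface.

In §3 we prove that tameness survives gluing along $\pi_1$-injective pieces. This settles the case $e>0$.

For $e=0$ the surface starts as a satellite of a copy $G$ of $\#5\mathbb{RP}^2$ with Euler number 2, whose complement contains $E_m$. The pattern is built in §4 and the companion $G$ in §5. The pattern has $\chi=-10$, which explains the bound in Theorem A.

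The idea of detecting exotic structures in a universal covering assembled from boundary sums is taken from Davis, Hayden, Huang, Ruberman and Sunukjian [DHHRS], who use it with the adjunction inequality. Gluing along incompressible faces is used for surface exteriors in [Bay], and the degree of satellites is studied in [BM].

## §2. The degree obstruction

### 2.1. Miyazawa's degree

Let $Z$ be a closed, oriented, simply connected 4-manifold. Let $\iota$ be an involution of $Z$ whose fixed set is a non-empty surface, and assume that the $(-1)$-eigenspace of $\iota$ in $H^2(Z;\mathbb R)$ is negative definite.

Call a spin$^c$ structure $\mathfrak s$ *admissible* if $\iota^*\mathfrak s=\bar{\mathfrak s}$ and $c_1(\mathfrak s)^2=\sigma(Z)$. It then has a real structure, unique up to isomorphism. The absolute value of the degree of the real Bauer–Furuta map is an invariant $\deg(Z,\mathfrak s)$ of $(Z,\iota,\mathfrak s)$, introduced in [Mi]. We use two of its properties [Ba, §1.2, items 6 and 7]:

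- $\deg(Z,\mathfrak s)$ is odd, and in particular non-zero;
- $\deg(Z_1\#Z_2,\mathfrak s_1\#\mathfrak s_2)=\deg(Z_1,\mathfrak s_1)\deg(Z_2,\mathfrak s_2)$ for an equivariant connected sum at fixed points.

### 2.2. Models

Fix an odd $m$. Let $X_m$ be the double branched cover of $(S^4,P_m)$; it is a homotopy $\overline{\mathbb{CP}}^2$.

A *plain model* is a connected sum of $a\ge0$ copies of $X_m$, the empty sum being $S^4$. An *equivariant model* is obtained from $S^4$, with the rotation about a 2-sphere, by finitely many equivariant sums of two kinds:

- with $X_m$ and its covering involution, at a fixed point;
- with two interchanged copies of $X_m$, at a free orbit.

The second operation is the same as a sum at a fixed point with $X_m\#X_m$, the double cover of $X_m$ branched along an unknotted sphere.

The quotient $(Y_Z,F_Z)$ of an equivariant model $Z$ is therefore a connected sum of pairs $(S^4,P_m)$ and $(X_m,\text{unknot})$. In particular, $\pi_1(Y_Z\smallsetminus F_Z)$ is cyclic and generated by a meridian.

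We need two more involutions. Perform surgery on a meridian of the unknot in $S^4$, with either framing. The unknot and the belt sphere become two fibers of an $S^2$-bundle over $S^2$. The double covers $Q_0,Q_1$ branched along these two fibers are diffeomorphic to $S^2\times S^2$, and the involutions act trivially on homology. So their spin structures are admissible.

Choose admissible structures on $X_m$ and $X_m\#X_m$. Let $N_m$ be the product of the degrees of $X_m$, $X_m\#X_m$, $Q_0$ and $Q_1$. For each equivariant model $Z$, the manifold $Z\#Q_j$ has an admissible structure whose degree divides a power of $N_m$.

### 2.3. Tame orbifolds

By an *orbifold* we mean a pair $O=(Y,G)$, where $Y$ is a connected oriented 4-manifold, possibly non-compact, and $G$ is a properly embedded surface, possibly empty, with cone angle $\pi$. Its group $\pi(O)$ is the quotient of $\pi_1(Y\smallsetminus G)$ by the squares of the meridians. We require that no meridian vanishes in $\pi(O)$. The universal covering $\widetilde O$ is then a smooth manifold with an action of $\pi(O)$.

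An orbifold $O$ without boundary is *$m$-tame*, or just *tame*, if

- every compact subset of $\widetilde O$ embeds in a plain model, and
- for every involution $\iota\in\pi(O)$, every compact $\iota$-invariant subset of $\widetilde O$ embeds equivariantly in an equivariant model.

Here embeddings are smooth, preserve orientation, and are defined on a neighborhood of the subset.

**Lemma 1.** *Let $O=(Y,G)$ be $m$-tame. Suppose that $E_{m'}$ embeds in $Y\smallsetminus G$, preserving orientation, so that $\pi_1(E_{m'})\to\pi(O)$ is injective. Then $m'$ divides a power of $N_m$.*

*Proof.* A component of the preimage of $E_{m'}$ in $\widetilde O$ is its connected double cover, on which an involution of $\pi(O)$ acts freely. Embed this component in an equivariant model $Z$. Passing to the quotient, we get $E_{m'}\subset Y_Z\smallsetminus F_Z$, and the double covering is non-trivial over $E_{m'}$. The cyclic group $\pi_1(Y_Z\smallsetminus F_Z)$ thus contains an element of order two. So it is $\mathbb Z/2$, and it is generated by the image of $\pi_1(E_{m'})$.

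Now $E_{m'}$ contains the exterior $C$ of $S_{m'}$. Let $\gamma$ be a parallel copy of $S^1\times\mathrm{pt}\subset\partial C=S^1\times S^2$, lying just outside $C$ and given the product framing. Perform surgery on $\gamma$, add the belt sphere to $F_Z$, and let $Z^*$ be the double branched cover of the resulting pair. We describe $Z^*$ in two ways.

First, $\gamma$ is homotopic, hence isotopic, to a meridian of $F_Z$ in $Y_Z\smallsetminus F_Z$. Therefore $Z^*=Z\#Q_j$ for $j=0$ or $1$.

Second, the surgery provides a 2-handle attached to $C$ along a meridian with the product framing, whose cocore lies on the belt sphere. The union of $C$ with this handle, together with the cocore, is the punctured pair $(S^4,S_{m'})$. Therefore $Z^*=\Sigma_{m'}\#Z'$ equivariantly, for some $Z'$.

Since $\Sigma_{m'}$ is a homotopy sphere, an admissible structure on $Z^*$ splits into admissible structures on these two summands. Hence $m'$ divides its degree. ∎

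## §3. Surgery on tame orbifolds

### 3.1. The basic examples

Let $\Phi_k$ denote the 2-sphere with $k\ge2$ punctures and one cone point of order two. Its universal covering is a plane, and every involution in its group acts as a rotation.

**Lemma 2.** *The following orbifolds are $m$-tame.*

1. *$(S^4,P_m)$, $(S^4,S_1)$ and $S^4\smallsetminus S_1$.*
2. *$D(M)=(\partial(M\times D^2),\partial M\times0)$ and $S^1\times\operatorname{int}M$, where $M$ is a compact, connected, orientable, irreducible 3-manifold with non-empty boundary.*
3. *A $\Phi_k$-bundle with oriented total space over a non-compact surface.*

*Proof.* In (1) the coverings are $X_m$, $S^4$ and $\mathbb R^4$.

In (2), the universal covering $\widetilde M$ is a 3-ball with a closed subset of its boundary removed [W, Theorem 8.1], and $\pi_1(M)$ is torsion-free. So the only involution in $\pi(D(M))=\pi_1(M)\times\mathbb Z/2$ is the meridian. The covering of $D(M)$ is an open subset of $\partial(B^3\times D^2)=S^4$, on which the meridian acts by rotating $D^2$. The covering of $S^1\times\operatorname{int}M$ is $\mathbb R^4$, and there are no involutions.

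In (3), the bundle becomes trivial over the universal covering of the base, and all involutions lie in the group of the fiber. So we obtain $\mathbb R^4$ with a linear rotation. ∎

### 3.2. Sums along $\pi_1$-injective pieces

Let orbifolds $O_v$ be indexed by the vertices of a finite connected graph. For each edge $\varepsilon=vw$, let $U_\varepsilon$ be a connected orbifold with connected boundary. Suppose that it is embedded as a closed subset in $O_v$ and, with the opposite orientation, in $O_w$, and that all these images are disjoint.

Remove the interiors of the images and identify the two copies of each $\partial U_\varepsilon$. We call the result $O$ the *sum along the $U_\varepsilon$*.

**Lemma 3.** *Assume that the $O_v$ are tame and that each $U=U_\varepsilon$ satisfies the following conditions.*

- (a) *$\pi(U)$ injects into the groups of both adjacent $O_v$.*
- (b) *The map $\pi(\partial U)\to\pi(U)$ is onto, and its kernel vanishes in $\pi(O)$.*
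- (c) *Every compact subset of $\widetilde U$ lies in a smooth 4-ball $\beta\subset\widetilde U$. Given an involution in $\pi(U)$, one can choose $\beta$ invariant, with the involution acting as the rotation about a 2-disc.*

*Then $O$ is tame, and each $\pi(O_v)$ injects into $\pi(O)$.*

*Proof.* By (a), (b) and Van Kampen's theorem, $\pi(O)$ is the fundamental group of the graph of groups formed by the $\pi(O_v)$ and $\pi(U_\varepsilon)$. So the vertex groups inject, and $\widetilde O$ is a tree of spaces over the Bass–Serre tree [S]. A vertex space is a copy of $\widetilde O_v$ with the interiors of the lifts of the $U_\varepsilon$ removed. Adjacent vertex spaces are glued along a *wall*, which is a copy of $\partial\widetilde U_\varepsilon$.

Let $K\subset\widetilde O$ be compact. Choose a finite subtree $T$ which includes all the vertex spaces and walls meeting $K$. For each edge of $T$, choose a ball $\beta$ in the corresponding copy of $\widetilde U_\varepsilon$ which contains the part of $K$ on that wall. This part lies in $\partial\beta$.

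For each vertex $x$ of $T$, take the part of $K$ in its vertex space together with the adjacent balls. This is a compact subset of a copy of $\widetilde O_v$, so it embeds in a plain model $Z_x$. The balls are disjoint, and their interiors miss $K$. Form the connected sum of the $Z_x$ along these balls. The result is a plain model containing $K$. Applying this to a larger compact set embeds a neighborhood of $K$.

Now let $K$ be invariant under an involution $\iota$. The involution fixes a non-empty subtree and inverts no edge. Choose $T$ and the family of balls invariant, using (c) on the fixed edges. At a fixed vertex, $\iota$ belongs to the vertex group, and we take $Z_x$ to be an equivariant model. At a pair of interchanged vertices we take two copies of one plain model.

The sums along fixed edges are then equivariant sums at fixed points, and all other sums come in interchanged pairs. The result is an equivariant model. ∎

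Conditions (b) and (c) clearly hold for the following pieces:

- $B^4$, $(B^4,B^2)$ and $S^1\times(B^3,B^1)$;
- $\Sigma\times[0,\infty)$, where $\Sigma$ is $T^2\times\mathbb R$ or a $\Phi_k$-bundle over a circle.

The first two pieces show that connected sums of tame orbifolds, at regular or at singular points, are tame.

The last piece gives a cutting principle. Cut $O$ along finitely many disjoint two-sided hypersurfaces $\Sigma$ of the listed kinds, each properly embedded. If they are $\pi$-injective in the adjacent parts and the interiors of the parts are tame, then $O$ is tame. To see this, attach an outer collar $\Sigma\times[0,\infty)$ to each side of each cut.

### 3.3. Adding handles

**Lemma 4.** *Let $F$ be a closed connected surface in a closed 4-manifold $Y$, and let $p\ge0$. In each of the two situations below there is a connected surface $F'$ with $\chi(F')=\chi(F)-2p$, having the same orientability and normal Euler number as $F$.*

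1. *If $(Y,F)$ is tame, then $F'\subset Y$ and $(Y,F')$ is tame.*
2. *Suppose that $Y\smallsetminus F$ is tame, and that a meridian of $F$ and two given based loops $x_1,x_2$ have infinite order in $\pi_1(Y\smallsetminus F)$. Then $F'\subset Y'$, where $Y'$ is obtained from $Y$ by replacing a neighborhood of $x_1\vee x_2$ with the exterior of a wedge of two circles in $S^4$. The manifold $Y'\smallsetminus F'$ is tame, and $\pi_1(Y\smallsetminus F)$ injects into its group.*

*Proof.* All the surfaces below are regarded as singular loci in case (1), and are deleted in case (2).

Let $O^+$ be $Y$ with $F$ and two unlinked unknotted spheres $a,b$ in a small ball. Let $O^-$ be $S^4$ with three unlinked unknotted spheres $c,a',b'$. Both are connected sums of tame orbifolds, hence tame.

Each of their groups has the form $\Gamma_0*\Gamma_1$. The factor $\Gamma_0$ comes from $F$ or from $c$. The factor $\Gamma_1$ is the free product of the meridian groups of the other two spheres, so it is infinite.

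Take distinct non-trivial elements $u_j\in\Gamma_1$ and a non-trivial $h\in\Gamma_0$. Then the subgroups
$$u_j\Gamma_0u_j^{-1}\quad(j=1,\dots,p+5),\qquad h\Gamma_1h^{-1}$$
generate their free product. Indeed, they are the stabilizers of the leaves of a finite subtree of the Bass–Serre tree. Edge stabilizers are trivial, so the ping-pong argument applies.

In $\pi(O^+)$ choose a meridian of $F$ in each of the first $p+3$ subgroups, and the meridians of $a$ and $b$ in $h\Gamma_1h^{-1}$. In case (2) choose also the conjugates of $x_1$ by $u_{p+4}$ and of $x_2$ by $u_{p+5}$; as based loops in $Y$, they are homotopic to $x_1,x_2$. Make the same choices in $\pi(O^-)$, with $c$ in place of $F$ and with the meridian of $c$ in place of $x_1$ and $x_2$.

On each side, represent the meridians by $p+5$ arcs from the base point to the surfaces, and the other two elements, in case (2), by loops. A regular neighborhood $U$ of this graph is a boundary sum of $p+5$ pairs $(B^4,B^2)$ and, in case (2), two copies of $S^1\times B^3$.

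By our choices $U$ satisfies (a), and $\pi(\partial U)=\pi(U)$ gives (b). In case (1), $\widetilde U$ is a boundary sum of balls along a tree, and each involution rotates one of these balls. In case (2), every compact subset of $U$ lies in a 4-dimensional 1-handlebody onto which $U$ deformation retracts. This gives (c) in both cases.

Form the sum along $U$, matching the discs as follows: $F$ with $c$ exactly $p+1$ times; $F$ once with each of $a',b'$; and $c$ once with each of $a,b$. If $F$ is orientable, orient the discs coherently.

The six surfaces merge into a connected surface $F'$, and
$$\chi(F')=\chi(F)+10-2(p+5)=\chi(F)-2p.$$
Normal Euler numbers add, because normal fields can be matched along the discs. In dimension four, homotopic graphs are isotopic, so the ambient manifold is as stated. Lemma 3 completes the proof. ∎

### 3.4. Proof of Theorem B for $e>0$

Let $F=\#k\mathbb{RP}^2$. Put $n=e/2\ge1$ and $p=(k-n)/2$, which is a non-negative integer. Applying Lemma 4(1) to the unknot gives an orientable surface $F_0\subset S^4$ of genus $p$. The pair $(S^4,F_0)$ is tame for all $m$, since only the model $S^4$ is involved. Put
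$$F_m=F_0\#P_m\#\cdots\#P_m\qquad(n\text{ copies of }P_m).$$

This surface has the required type. It is obtained from $F_1$ by replacing $n$ copies of $E_1$ in the complement with $E_m$.

The orbifold $(S^4,F_m)$ is $m$-tame by Lemmas 2 and 3. The group $\pi_1(E_m)$ is generated by a meridian, so it injects into the orbifold group. An orientation preserving diffeomorphism $(S^4,F_{m'})\to(S^4,F_m)$ therefore gives an embedding of $E_{m'}$ to which Lemma 1 applies. ∎

## §4. A satellite pattern over $\#5\mathbb{RP}^2$

### 4.1. The statement

Let $N$ be the plane bundle over $G=\#5\mathbb{RP}^2$ with oriented total space and Euler number 2. Let $\overline N$ be the sphere bundle obtained by adding a section $G_\infty$ at infinity.

**Lemma 5.** *There are closed connected surfaces $\Lambda\subset N$, one orientable and one non-orientable, with $\chi(\Lambda)=-10$ and normal Euler number $0$, such that*

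1. *the orbifold $V=(\overline N\smallsetminus\Lambda,G_\infty)$ is tame;*
2. *a meridian of $\Lambda$ has infinite order in $\pi(V)$;*
3. *the orbifold group of a tubular neighborhood of $G_\infty$ injects into $\pi(V)$.*

The proof occupies the rest of this section.

### 4.2. Construction of the pattern

We assemble $G$ from a four-holed sphere $B$, four annular *necks* attached to $\partial B$, and a surface $B'$ attached to the other ends of the necks. Here $B'$ is the disjoint union of an annulus and a two-holed projective plane. The result is non-orientable with $\chi=-3$, as required.

*Over $B$.* Let $B$ be the round sphere minus small discs centered at four points $z_1,\dots,z_4$, and take $N|_B=TB$. For $b\in B$, let $s_i(b)$ be the tangent vector pointing towards $z_i$, of length $\cot(\frac12\operatorname{dist}(b,z_i))$. This is a stereographic projection from $b$, so $s_1,\dots,s_4$ are disjoint smooth sections. They form the part of $\Lambda$ over $B$. (Their monodromy expresses the generalized lantern relation.)

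Trivialize $TS^2$ over the disc around $z_i$. Along the boundary circle of this disc, the three sections $s_j$, $j\ne i$, are almost constant, while $s_i$ is large and radial. After an isotopy and a rescaling, the former are three constant points inside the unit disc $D\subset\mathbb C$, and $s_i=2e^{\sqrt{-1}\theta}$, where $\theta$ parametrizes the circle.

*Over the necks.* Extend this trivialization over the $i$-th neck $S^1\times[0,1]$, and continue $s_i$ by the same formula. Continue the other three sheets as $S^1\times\tau_i$, where $\tau_i\subset[0,1]\times D$ is a two-string tangle. It has three ends at the given points of $0\times D$, and its fourth end is $(1,0)$.

We choose $\tau_i$ so that the four-punctured boundary sphere is incompressible in its exterior $C_i$. The sum of two rational tangles $\frac13+\frac13$ has this property, since its double branched cover is Seifert fibered over a disc with two exceptional fibers (cf. [L]). The exterior $C_i$ is irreducible. The three-punctured disc in $0\times D$ is a deformation retract of the four-punctured sphere, so its group injects into $\pi_1(C_i)$.

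Position the tangles so that, for $i=1,2,3,4$, the string with both ends on $0\times D$ joins the sheets numbered $(2,3)$, $(1,4)$, $(2,4)$, $(1,3)$ respectively. Orient $s_1,s_2$ like $B$, and $s_3,s_4$ in the opposite way. The part of $\Lambda$ constructed so far is then connected and oriented. Over the far end of each neck it has two oppositely oriented sheets, which after a translation are $\pm e^{\sqrt{-1}\theta}$.

*Over $B'$.* Take $N|_{B'}=L\oplus\mathbb R$, where $L$ is the orientation line bundle of $B'$, and let $\Lambda$ be the set of unit vectors of $L$. This is the orientation double cover of $B'$, so it is canonically oriented.

At each boundary circle there are two fiberwise isometries which match the sheets and respect the orientations of the total spaces. They differ by $-1$, and exactly one of them respects the orientations of the sheets. Using that one at all four circles gives an orientable $\Lambda$. Using the other one at just one end of the annulus in $B'$ gives a non-orientable $\Lambda$. In both cases $\Lambda$ is connected and
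$$\chi(\Lambda)=4\chi(B)+2\chi(B')=-10.$$

*The Euler numbers.* The section $1\in\mathbb R$ of $N|_{B'}$ vanishes nowhere. On $\partial B'$ it is homotopic to the radial field $e^{\sqrt{-1}\theta}$. By the Poincaré–Hopf theorem, the Euler number of $N$ is $\pm\chi(B)=\mp2$. We orient the total space so that it equals 2.

The orientable $\Lambda$ has normal Euler number 0, because $H_2(N;\mathbb Z)=0$. The same section $1\in\mathbb R$ is a normal field to $\Lambda$ over $B'$, and changing the gluing only changes its sign along one boundary circle of $B'$. So the non-orientable $\Lambda$ also has normal Euler number 0.

### 4.3. Tameness of the pattern

Over $B$ and $B'$, the orbifold $V$ is a bundle with fiber $\Phi_4$ and $\Phi_2$ respectively. The interiors of these parts are tame by Lemma 2(3), and their boundary components are $\pi$-injective in them.

Consider the part of $V$ over the interior of a neck. Cut it along $S^1\times(0,1)\times\partial D\cong T^2\times\mathbb R$. The inner part is $S^1\times\operatorname{int}C_i$, and the outer part is a $\Phi_2$-bundle over an open annulus. The curve $\partial D$ has infinite order in $\pi_1(C_i)$, where it is a meridian, and also in $\pi(\Phi_2)$. So the cut is $\pi$-injective on both sides, and the neck is tame by 3.2.

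The neck fibers over the circle of the coordinate $\theta$, and the group of the fiber is
$$\pi_1(C_i)*_{\langle\partial D\rangle}\pi(\Phi_2).$$
The two ends of the neck are subbundles. At the end adjacent to $B'$, the fiber group is the factor $\pi(\Phi_2)$. At the end adjacent to $B$, it is $\pi_1(D\smallsetminus3\text{ points})*_{\langle\partial D\rangle}\pi(\Phi_2)$. This group injects into the amalgam above, by the choice of $\tau_i$ and the normal form theorem. Thus both ends are $\pi$-injective in the neck.

Cutting $V$ over the eight circles now proves (1), and shows that $\pi(\Phi_4)$ injects into $\pi(V)$. This gives (2). It also shows that the meridian $g$ of $G_\infty$ is non-trivial in $\pi(V)$.

The orbifold group of a neighborhood of $G_\infty$ is an extension of $\pi_1(G)$ by $\langle g\rangle=\mathbb Z/2$. Its map onto $\pi_1(G)$ factors through $\pi(V)$, by means of the bundle projection. Together with $g\ne1$, this gives (3). ∎

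## §5. The companion and the case of zero Euler number

### 5.1. An incompressible companion

**Lemma 6.** *For each odd $m$ there are a closed 4-manifold $Y$ and a surface $G\cong\#5\mathbb{RP}^2$ in $Y$, with normal Euler number 2, having the following properties.*

1. *The orbifold $(Y,G)$ is $m$-tame.*
2. *$Y\smallsetminus G$ contains a copy of $E_m$, whose group is generated by a meridian of $G$. Outside this copy, the pair $(Y,G)$ does not depend on $m$.*
3. *The map $\pi_1(G)\to\pi_1(Y)$ is injective.*
4. *There are based loops $x_1,x_2$, of infinite order in $\pi_1(Y)$, such that replacing a neighborhood of $x_1\vee x_2$ with the exterior of a wedge of two circles in $S^4$ gives $S^4$, for any gluing.*

*Proof.* Let $W$ be a one-holed torus and let $H=W\times[0,1]$. Put
$$(Y_0,G_0)=D(H)\#(S^4,P_m).$$
This orbifold is tame. We have $Y_0=\#2(S^1\times S^3)$, and $G_0\cong\#5\mathbb{RP}^2$ has Euler number 2. The exterior of $G_0$ is the union of the exterior of $\partial H$ with $E_m$, along a solid torus. We push $E_m$ slightly into its interior.

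Make the connected sum away from $W_0=W\times0$. The rest of $G_0$ is a one-holed $\#3\mathbb{RP}^2$. Divide it into a two-holed projective plane $W_1$, adjacent to $W_0$, and a one-holed Klein bottle $W_2$. Denote the dividing curves by $A_1=\partial W_0$ and $A_2=\partial W_2$.

We claim that each $W_i$ is $\pi_1$-injective in $Y_0$. This is clear for $W_0$. For the other two, write
$$\pi_1(W_1\cup W_2)=\langle u,v,w\rangle,\quad A_1=u^2v^2w^2,\quad \pi_1(W_2)=\langle u,v\rangle,\quad \pi_1(W_1)=\langle w,A_1\rangle.$$
The elements $u,v,w$ generate the free group $\pi_1(Y_0)$ of rank two, and $A_1$ maps to a non-trivial commutator. Hence $u+v+w=0$ in $H_1(Y_0)=\mathbb Z^2$, so $u,v$ form a basis of this group and $w\ne0$.

It follows that $u$ and $v$ do not commute in $\pi_1(Y_0)$. Neither do $w$ and $A_1$: otherwise they would be powers of one element with non-zero homology class, which would force $A_1=1$. Two non-commuting elements of a free group generate a free group of rank two. This proves the claim.

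Let $M$ be the exterior of a trefoil, with meridian $\mu$ and longitude $\lambda$. For $j=1,2$, form the sum of $(Y_0,G_0)$ with a copy of $D(M)$ along $U=S^1\times(B^3,B^1)$. We embed $U$ as a thin neighborhood of $A_j$ on one side, and of $\mu\subset\partial M\times0$ on the other. Call the result $(Y,G)$.

Lemma 3 gives (1), and (2) is clear. The surface $G$ is $G_0$ with two annuli replaced by annuli from the tori $\partial M$. So its topological type and Euler number are unchanged.

The group $\pi_1(Y)$ is obtained by amalgamating $\pi_1(Y_0)$ with two copies of $\pi_1(M)$, along $A_j=\mu$. A non-trivial element of $\pi_1(G)$ which is conjugate into some $\pi_1(W_i)$ survives in it, by the claim.

Any other non-trivial element is represented by a cyclically reduced loop crossing the new annuli. Each crossing contributes an element of $\lambda^{\pm1}\langle\mu\rangle$, which is not in $\langle\mu\rangle$. Between two consecutive crossings of the same annulus, the loop contributes an element of $\pi_1(W_i)\smallsetminus\langle A_j\rangle$. By the claim, this element is not in $\langle A_j\rangle\subset\pi_1(Y_0)$. So the image in $\pi_1(Y)$ is cyclically reduced and non-trivial. This proves (3).

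Let $x_1,x_2$ represent the standard basis of $\pi_1(Y_0)$, away from $G_0$ and $E_m$. The exterior of $x_1\vee x_2$ in $Y_0$ is $\natural2(S^1\times B^3)$. So the replacement in (4) turns $Y_0$ into $S^4$, for any gluing, by [LP].

The exterior of $\mu$ in $\partial(M\times D^2)$ is the exterior of the spun trefoil. Thus the replacement turns $Y$ into a manifold obtained from $S^4$ by substituting this exterior for the neighborhoods of two disjoint circles. These circles can be moved into disjoint balls. Each substitution is therefore a connected sum with $S^4$ or with the Gluck twist of a spun knot, and the latter is $S^4$ by [G]. This proves (4). ∎

### 5.2. Proof of Theorem B for $e=0$

Since $e=0$, the Euler characteristic of $F$ is even, so $\chi(F)=-10-2p$ with $p\ge0$. Take the surface $\Lambda$ of Lemma 5 with the same orientability as $F$. Place it in $Y$ by identifying $N$ with the interior of a thin tubular neighborhood of $G$.

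The manifold $Y\smallsetminus\Lambda$ is the sum of $V$ and $(Y,G)$ along an orbifold disc bundle $U$, embedded around $G_\infty$ and around $G$. We check the conditions of Lemma 3.

- Condition (a) follows from Lemma 5(3) for $V$. For $(Y,G)$ it follows from Lemma 6(3), since the meridian $g$ is non-trivial in $\pi(Y,G)$.
- The map $\pi_1(\partial U)\to\pi(U)$ is onto, and its kernel is normally generated by $g^2$. This element already vanishes in $\pi_1(E_m)$, by Lemma 6(2). So (b) holds.
- We have $\widetilde U=\mathbb R^2\times D^2$. The only involution in $\pi(U)$ is $g$, which rotates the disc. So (c) holds.

Hence $Y\smallsetminus\Lambda$ is $m$-tame, and both $\pi(V)$ and $\pi(Y,G)$ inject into its group. In particular, $\pi_1(E_m)$ injects, and a meridian of $\Lambda$ has infinite order.

Now apply Lemma 4(2) to $\Lambda$ and the loops $x_1,x_2$. By Lemma 6(4), we obtain a surface $F_m\subset S^4$, homeomorphic to $F$, with normal Euler number 0. Its complement is $m$-tame.

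The graph used in Lemma 4 can be chosen outside $E_m$, because $\pi_1(\partial E_m)\to\pi_1(E_m)$ is onto. Replacing $E_1$ by $E_m$ changes none of the groups involved, so one choice of graph serves for all $m$. Thus $F_m$ is obtained from $F_1$ as in Theorem B(1), and $\pi_1(E_m)$ injects into $\pi_1(S^4\smallsetminus F_m)$.

An orientation preserving diffeomorphism $S^4\smallsetminus F_{m'}\to S^4\smallsetminus F_m$ would embed $E_{m'}$, injectively on $\pi_1$, in an $m$-tame manifold. By Lemma 1, $m'$ would then divide a power of $N_m$. ∎
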